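\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{klemma}{Key Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Hel}{\mathsf{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\supp}{supp}

\title[The asymptotic torsion order of magnetic fields]{The asymptotic torsion order of magnetic fields via link Floer homology}
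\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an invariant of arbitrary divergence free vector fields on compact domains of $\R^3$ which bounds the $L^2$-energy from below and is not a function of the helicity, even for ergodic fields. No invariant subdomains and no vanishing of lower order invariants are assumed. When closed field lines have measure zero, the invariant is the linear growth rate of the Floer torsion order of long field lines, and it is $C^1$-continuous. It is positive for flux tubes modeled on any nontrivial knot or fibered link, in particular on the Borromean rings. As a consequence we obtain $C^1$-open sets of fields, containing fields of zero helicity, on which the relaxed energy is uniformly bounded away from zero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A magnetic field $B$ frozen in an incompressible plasma evolves by volume preserving diffeomorphisms, and one would like to know when its topology keeps the energy away from zero \cite{Moffatt85}. The classical obstruction is the helicity $\Hel(B)$. It is defined for every field, it equals the average asymptotic linking number of field lines, and it bounds the energy \cite{Arnold86}. It vanishes, however, for untwisted flux tubes modeled on the Borromean rings. Arnold and Khesin \cite[p.~176]{AK} asked for higher invariants which are defined for generic fields and bound the energy when the helicity does not; see also \cite[Problem 34]{KMS} and \cite[Appendix A]{Melikhov}. The third order helicities of Berger \cite{Berger}, Laurence and Stredulinsky \cite{LS} and Komendarczyk \cite{Kom1,Kom2} do this for fields preserving three disjoint unlinked domains. Such domains are fragile: a $C^1$-generic incompressible flow on a closed $3$-manifold is topologically mixing \cite{Bessa}.

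The purpose of this paper is to construct a higher invariant $\T(B)$ without such assumptions. It has the features established for the third order helicity in \cite{Kom2}: an ergodic interpretation, invariance, an energy bound, and sensitivity to the Borromean rings. In addition it is continuous at every field whose closed lines have measure zero, so the resulting energy bound survives perturbations which destroy all invariant tubes.

Two groups of results show what such an invariant cannot look like. Every regular integral invariant is a function of the helicity \cite{Kud,EPT}. For ergodic fields the same is true of the asymptotic signature \cite{GG01} and of the asymptotic Vassiliev invariants \cite{BM}. We use instead the \emph{torsion order} $\Ord$ of link Floer homology \cite{AE,JMZ}. It grows linearly along a field line, whereas the signature grows quadratically, and under split union it takes a maximum rather than a sum. Oppositely twisted parts of a field therefore do not cancel.

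The closest earlier constructions are the following. The asymptotic crossing number of Freedman and He \cite{FH}, minimized over diffeomorphisms, bounds the energy of every field. To our knowledge its positivity has been established only from nonzero asymptotic linking or from invariant knotted or linked tubes. The trunkenness of Dehornoy and Rechtman \cite{DR} is independent of the helicity and is related to the trunk of long orbits; we are not aware of an energy inequality for it. Akhmet'ev \cite{Akh} studies higher invariants built from finite type invariants of closed lines.

Our tools have the following origins. The behavior of $\Ord$ under band moves and sums is taken from \cite{OSS,JMZ}, and its growth under cabling of knots from Hom, Lidman and Park \cite{HLP}, who extended \cite{HKP}. Its behavior under replacement of rational tangles was studied in \cite{Eft}. The dissection in the energy estimate is in the spirit of Pardon's work on distortion \cite{Pardon}. The comparison of monodromies in the appendix extends an argument of Ozsv\'ath and Szab\'o \cite{OS05} from the extreme Alexander grading to a long range of gradings.

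Section \ref{sec:2} contains the definition, the main theorems and the Key Lemma. The theorems are proved in Section \ref{sec:3} and the Key Lemma in Section \ref{sec:4}. The appendix gives a lower bound for the torsion order of cables of fibered links.

\section{Statement of results}\label{sec:2}

Links are oriented and piecewise smooth. For a link $L$ let $HFL^-(L)$ be its link Floer homology over $\F[v]$, with one pair of basepoints on each component and all variables set equal to $v$ \cite{OS08,JMZ}. This is the collapsed grid homology of \cite[Chapter 8]{OSS}. It is a finitely generated module of positive rank, and
\[
 \Ord(L):=\min\{k\ge0:\ v^k \text{ annihilates the torsion submodule of } HFL^-(L)\}.
\]

By a \emph{pair} $(X,\mu)$ we mean a smooth compactly supported vector field on $\R^3$ together with a finite, compactly supported invariant measure. The pair is \emph{aperiodic} if the union of the nonconstant periodic orbits has measure zero, and $\nabla X=0$ at $\mu$-almost every zero of $X$.

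A \emph{magnetic field} is a smooth divergence free field $B$ on a compact domain $\Omega\subset\R^3$ with smooth boundary, tangent to $\partial\Omega$. Extending $B$ arbitrarily we get a pair $(B,\vol|_\Omega)$. The condition on zeros is automatic for the volume, so $B$ is aperiodic exactly when its closed lines have measure zero. This holds for ergodic fields, and it is the generic situation (cf.\ \cite{Robinson}).

We approximate a pair by links made of long pieces of field lines, allowing a small error. An \emph{$\eta$-orbit} of $X$ is a smooth curve $\gamma:[0,T]\to\R^3$, either immersed or constant, with
\begin{equation}\label{eq:eta}
 |\gamma'-X(\gamma)|\le\eta,\qquad |\gamma''-\nabla X(\gamma)\,\gamma'|\le\eta\,|\gamma'| .
\end{equation}
For example, an orbit segment of a field $\eta$-close to $X$ in $C^1$ is an $\eta$-orbit.

\begin{definition}\label{def:disc}
A \emph{discretization} of $(X,\mu)$ is a sequence $(L_n,\eps_n)$ of links and positive weights $\eps_n\to0$, together with finite lists of $\eta_n$-orbits, $\eta_n\to0$, all contained in one ball, such that:
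\begin{itemize}
\item[$(a)$] $L_n$ is a concatenation of the nonconstant $\eta_n$-orbits of the list, called \emph{flow arcs}, and of further smooth arcs, called \emph{closing arcs};
\item[$(b)$] the measures $\eps_n\sum_\gamma\gamma_*(dt)$, summed over the list, converge weakly to $\mu$;
\item[$(c)$] the number of arcs of $L_n$, and the total length and total curvature of the closing arcs, are $o(1/\eps_n)$.
\end{itemize}
The \emph{asymptotic torsion order} of $(X,\mu)$ is
\[
 \T(X,\mu):=\sup\ \limsup_{n\to\infty}\ \eps_n\Ord(L_n),
\]
the supremum taken over all discretizations. For a magnetic field, $\T(B):=\T(B,\vol|_\Omega)$.
\end{definition}

For aperiodic fields the supremum is superfluous, and $\T(B)$ can be read off from actual field lines. Let $\bar{\mathscr O}_T(x)$ be the orbit of $x$ up to time $T$, closed up by a polygonal path with a bounded number of edges and bounded length. The paths are arbitrary provided the resulting curves are embedded and disjoint. We omit $\bar{\mathscr O}_T(x)$ if $B(x)=0$.

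\begin{theorem}\label{th:main}
Let $B$ be a magnetic field on $\Omega$.
\begin{itemize}
\item[$(i)$] $\T(B)$ is finite and independent of the extension of $B$, and $\T(\lambda B)=\lambda\T(B)$ for $\lambda>0$. It is an invariant of $B$ under volume preserving diffeomorphisms of $\R^3$, and of the $2$-form $\iota_B\vol$ under all orientation preserving ones.
\item[$(ii)$] If $B$ is aperiodic, then $\eps_n\Ord(L_n)\to\T(B)$ for every discretization. For almost every sequence $x_1,x_2,\ldots$ of points of $\Omega$,
\begin{equation}\label{eq:ergodic}
 \T(B)=\vol(\Omega)\lim_{k\to\infty}\lim_{T\to\infty}\frac{1}{kT}\Ord\bigl(\bar{\mathscr O}_T(x_1)\cup\dots\cup\bar{\mathscr O}_T(x_k)\bigr).
\end{equation}
If $B$ is ergodic, then $\T(B)=\vol(\Omega)\lim_{T\to\infty}\frac1T\Ord(\bar{\mathscr O}_T(x))$ for almost every $x$.
\item[$(iii)$] On the space of magnetic fields on $\Omega$ with the $C^1$ topology, $\T$ is upper semicontinuous everywhere and continuous at every aperiodic field.
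\end{itemize}
\end{theorem}

Two long orbits with the same statistics may follow entirely different itineraries. The main step in the proof is that this difference is invisible to $\Ord$ at the linear scale.

\begin{klemma}
If $(L_n,\eps_n)$ and $(L'_n,\eps_n)$ are discretizations of an aperiodic pair with the same weights, then $\eps_n\bigl(\Ord(L_n)-\Ord(L'_n)\bigr)\to0$.
\end{klemma}

Next we turn to the energy $E_2(B)=\int_\Omega|B|^2$.

\begin{theorem}\label{th:energy}
Every magnetic field satisfies
\begin{equation}\label{eq:potential}
 \T(B)\le 47\,\sup_{x\in\R^3}\int_\Omega\frac{|B(y)|}{|x-y|}\,dy .
\end{equation}
Consequently, for every volume preserving diffeomorphism $g$ of $\R^3$,
\begin{equation}\label{eq:energy}
 E_2(g_*B)\ \ge\ \frac{\T(B)^2}{2\cdot10^4\,\vol(\Omega)^{1/3}} .
\end{equation}
\end{theorem}

It remains to see that $\T$ carries information which the helicity does not. Let $\LL$ be an $\ell$-component link, framed by a Seifert surface (the fiber, if $\LL$ is fibered). Choose disjoint tubes around the components, each with volume preserving coordinates $(r,\vartheta,z)\in D\times\R/\Z$ compatible with the framing. Here $(r,\vartheta)$ are polar coordinates on a disc $D$. Fix a smooth radial function $f\ge0$, supported in the interior of $D$, with flux $\Phi=\int_Df>0$. On every tube put
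\begin{equation}\label{eq:model}
 X_\theta=\partial_z+2\pi\theta\,\partial_\vartheta,\qquad B_{\LL,\theta}=f\,X_\theta,\qquad B_\LL=B_{\LL,0},
\end{equation}
and extend $B_{\LL,\theta}$ by zero to a domain $\Omega$ containing the tubes in its interior. Since the framing comes from a Seifert surface, $\Hel(B_{\LL,\theta})=\ell\,\theta\,\Phi^2$. The Borromean rings are the closure of the homogeneous braid $(\sigma_1\sigma_2^{-1})^3$, hence fibered, and for them $B_\LL$ is the usual field of three untwisted flux tubes.

\begin{theorem}\label{th:positive}
Let $\LL$ be a nontrivial knot, or a fibered link other than the unknot.
\begin{itemize}
\item[$(i)$] $\Hel(B_\LL)=0$ and $\T(B_\LL)\ge\Phi$.
\item[$(ii)$] There is a $C^1$-open set $\mathcal U$ of magnetic fields on $\Omega$ on which $\T>\Phi/2$, such that $B_\LL$ is a $C^\infty$-limit of fields in $\mathcal U$ of zero helicity. In particular $E_2(g_*B)$ has a positive lower bound, uniform in $B\in\mathcal U$ and in volume preserving $g$.
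\end{itemize}
Furthermore:
\begin{itemize}
\item[$(iii)$] There are ergodic magnetic fields on solid tori, all with the same volume and flux and with zero helicity, for which $\T$ is arbitrarily large.
\end{itemize}
\end{theorem}

Stability as in $(ii)$ does not follow from the presence of linked tubes alone. The next proposition also shows that no invariant satisfying Theorem \ref{th:energy} and Theorem \ref{th:positive}$(i)$ can be continuous at all fields.

\begin{proposition}\label{prop:discont}
For the Hopf link $\LL$ there are a field $B_\LL$ as above and magnetic fields $B^\delta\to B_\LL$ in $C^\infty$ with $\inf_gE_2(g_*B^\delta)\to0$ as $\delta\to0$.
\end{proposition}

\begin{remark}
Arnold and Khesin envisaged a hierarchy of invariants modeled on the Milnor numbers. We obtain a single invariant of a different origin, and it is not given by an integral formula. It detects knotted tubes, for which there are no Milnor numbers. We do not know whether $\T(B_\LL)>0$ for every nontrivial link.
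\end{remark}

\section{Proof of Theorems \ref{th:main}, \ref{th:energy} and \ref{th:positive}}\label{sec:3}

\subsection{Torsion order of links and tangles}
Outside the appendix, only the following facts about $\Ord$ are used. We set $\Ord(\emptyset)=0$.
\begin{itemize}
\item[(O1)] The unknot has $\Ord=0$, and $\Ord(L\sqcup L')=\max\{\Ord(L),\Ord(L')\}$ for a split union.
\item[(O2)] An oriented band move changes $\Ord$ by at most $1$.
\item[(O3)] A knot and its mirror image have the same $\Ord$. For torus knots, $\Ord(T_{p,q})=\min\{p,q\}-1$ when $p,q>0$ \cite{JMZ}.
\item[(O4)] For a nontrivial knot $K$ and $p>1$, the $(p,q)$-cable satisfies $\Ord(K_{p,q})\ge\max\{p(\Ord(K)-1)+1,\ p\}$ \cite[Proposition 1.3]{HLP}.
\end{itemize}
For (O1), the complex of a connected sum is the tensor product of the complexes \cite[\S11]{OS08}. Both factors have homology of positive rank, so the K\"unneth formula over $\F[v]$ gives the maximum of the torsion orders. Adding a split unknot $O$ replaces the module by two copies of itself \cite[\S8.4]{OSS}, and $L\sqcup L'=L\#(L'\sqcup O)$. For (O2), suppose $L'$ arises from $L$ by a band move which increases the number of components. By \cite[Proposition 8.3.1]{OSS} there are module maps in both directions between $HFL^-(L)^{\oplus2}$ and $HFL^-(L')$ whose two compositions are multiplication by $v$. So if $v^k$ annihilates the torsion on one side, $v^{k+1}$ does so on the other.

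Let $\tau$ be an oriented tangle in a ball $Q$, closed components allowed. Its \emph{double} is the link in $S^3=Q\cup\bar Q$ formed by $\tau$ and its mirror image with reversed orientation. We write $\kappa(\tau)$ for the torsion order of the double. A \emph{height} on $Q$ is a function $\lambda\circ\psi^{-1}$, where $\psi$ is a piecewise linear (PL) or smooth homeomorphism from a convex body onto $Q$ and $\lambda\neq0$ is linear. The cardinality of a set $A$ is denoted by $|A|$.

\begin{lemma}\label{lem:tangle}\
\begin{itemize}
\item[$(a)$] If a height has $e$ interior local extrema on $\tau$, and is strictly monotone in between, then $\kappa(\tau)\le e$.
\item[$(b)$] If a disc $\Delta$ transverse to $\tau$ cuts $(Q,\tau)$ into $(Q_1,\tau_1)$ and $(Q_2,\tau_2)$, then $\kappa(\tau)\le\max\{\kappa(\tau_1),\kappa(\tau_2)\}+|\tau\cap\Delta|$.
\item[$(c)$] If links $L,L'$ agree outside the interior of $Q$ and meet $Q$ in tangles $\tau,\tau'$, then
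\[
 |\Ord(L)-\Ord(L')|\le|L\cap\partial Q|+\max\{\kappa(\tau),\kappa(\tau')\}.
\]
\item[$(d)$] If $L$ is a closed $p$-braid in a tubular neighborhood of a knot $K$, then $\Ord(L)\ge p(\Ord(K)-3)$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ We may assume that $Q$ is convex and the height is linear. If $e=0$, sweep $Q$ by level planes. The part of the tangle below the plane changes only by the birth of short boundary parallel arcs. Thus $\tau$ is trivial and its double is an unlink. In general, join each maximum to $\partial Q$ by an ascending arc and each minimum by a descending arc, in general position. Band moves along the $e$ doubled arcs turn the double of $\tau$ into the double of a tangle without extrema. Apply (O1) and (O2).

$(b)$ Join the points of $\tau\cap\Delta$ to $\partial\Delta$ by disjoint arcs in $\Delta$. Band moves along the doubled arcs are oriented, and they turn the double of $\tau$ into the split union of the doubles of $\tau_1$ and $\tau_2$.

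$(c)$ Let $|L\cap\partial Q|=2m$. Choose $m$ disjoint arcs in $\partial Q$, each joining an entrance point to an exit point. Band moves along them turn $L$ into $L_0\sqcup\hat\tau$ and $L'$ into $L_0\sqcup\hat\tau'$, with the same $L_0$ and with $\hat\tau,\hat\tau'\subset Q$. They also turn the double of $\tau$ into a split union containing $\hat\tau$. Hence $\Ord(L_0)\le\Ord(L')+m$ and $\Ord(\hat\tau)\le\kappa(\tau)+m$, so
\[
 \Ord(L)\le\max\{\Ord(L'),\kappa(\tau)\}+2m .
\]
Now exchange $L$ and $L'$.

$(d)$ We may assume $p>1$ and $K$ nontrivial. After an isotopy, $L$ and $K_{p,1}$ agree near a meridian disc. The rest of the solid torus is a ball in which both are braids. By $(a)$ and $(c)$, $\Ord(L)\ge\Ord(K_{p,1})-2p$, and (O4) applies.
\end{proof}

Let $\tc$ denote total curvature, including the angles at corners. The number of local extrema of $x\mapsto u\cdot x$ on a curve, averaged over unit vectors $u$, equals $\tc/\pi$ \cite{Milnor}. Therefore
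\begin{equation}\label{eq:tc}
 \kappa(\tau)\le\tc(\tau)/\pi\quad\text{if $Q$ is convex},\qquad \Ord(L)\le\kappa(L)\le\tc(L)/\pi,
\end{equation}
where in the second formula $L$ is regarded as a tangle in a large ball.

\subsection{Asymptotic torsion order}\label{sec:proofmain}
By \eqref{eq:eta}, the tangent of a flow arc turns at a rate at most $|\nabla X|+\eta_n$. So every discretization satisfies
\begin{equation}\label{eq:curv}
 \limsup_n\ \eps_n\tc(L_n\cap E)\le\int_E|\nabla X|\,d\mu\qquad\text{for compact }E.
\end{equation}
If $h(x,\xi)$ is continuous and positively homogeneous of degree one in $\xi$, and $\mathbf t$ is the unit tangent of $L_n$, then also
\begin{equation}\label{eq:varifold}
 \eps_n\int_{L_n}h(x,\mathbf t)\,ds\longrightarrow\int h(x,X(x))\,d\mu(x).
\end{equation}

Discretizations exist for every pair and every sequence $\eps_n\to0$. Indeed, $\mu$ is a weak limit of finite sums $\sum a_j\mu_j$ of ergodic probability measures. Represent $a_j\mu_j$ by a typical orbit segment of duration $a_j/\eps_n$, and let the number of terms grow slowly with $n$. A sufficiently $C^2$-small generic perturbation makes the nonconstant segments embedded and disjoint and leaves them $\eta_n$-orbits. Close each of them by a generic path with two edges.

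\begin{proof}[Proof of Theorem \ref{th:main}]
$(i)$ Finiteness follows from \eqref{eq:tc} and \eqref{eq:curv}. Let $g$ be an orientation preserving diffeomorphism of $\R^3$, and let $\alpha=\gamma'-X$ and $\beta=\gamma''-\nabla X\gamma'$ be the two errors in \eqref{eq:eta}. For the curve $g\circ\gamma$ and the field $g_*X$ the errors are $Dg\,\alpha$ and $Dg\,\beta+D^2g(\gamma',\alpha)$. If instead $\gamma$ is reparametrized for $fX$, with $f>0$ smooth, they are $f\alpha$ and $f^2\beta+f\,df(\gamma')\,\alpha$. In both cases $\eta$-orbits become $C\eta$-orbits. Moreover $g$ preserves link types and condition $(c)$ of Definition \ref{def:disc}. Hence
\begin{equation}\label{eq:invariance}
 \T(g_*X,g_*\mu)=\T(X,\mu),\qquad \T(fX,\mu)=\T(X,f\mu),
\end{equation}
where in the second identity $\mu$ is invariant under $fX$. Clearly $\T(X,\lambda\mu)=\lambda\T(X,\mu)$. These identities give the homogeneity and both invariance statements.

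Let $X,X'$ be two extensions of $B$, and take a discretization for $X$. For fixed $r>0$ the flow arcs spend time $o(1/\eps_n)$ at distance more than $r/2$ from $\Omega$. By the coarea formula they cross some level of this distance between $r/2$ and $r$ only $o(1/\eps_n)$ times. Declare the pieces beyond that level to be closing arcs, and discard the constant curves there. The remaining pieces are $(\eta_n+Cr)$-orbits of $X'$. Letting $r\to0$ slowly, we see that the same links discretize $X'$.

$(ii)$ We show that, for any aperiodic pair and any two discretizations,
\begin{equation}\label{eq:fekete}
 \limsup_n\eps_n\Ord(K_n)\le\liminf_n\delta_n\Ord(L_n).
\end{equation}
Passing to subsequences, we may assume that both sides are limits and that $\delta_n/\eps_n\to0$. The link $K_n$ has $o(1/\eps_n)$ components. Join them by thin bands along generic straight segments. The result is again a discretization, and by (O2) the limit is unchanged. So assume that $K_n$ is a knot.

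Let $p_n=\lfloor\eps_n/\delta_n\rfloor$, and let $K'_n$ consist of $p_n$ translates of $K_n$ by distinct, very small multiples of a generic vector. Then $(K'_n,\delta_n)$ is a discretization, and $K'_n$ is a closed $p_n$-braid in a neighborhood of $K_n$. The Key Lemma and Lemma \ref{lem:tangle}$(d)$ give
\[
 \delta_n\Ord(L_n)=\delta_n\Ord(K'_n)+o(1)\ge\delta_np_n(\Ord(K_n)-3)+o(1)=\eps_n\Ord(K_n)+o(1).
\]
This proves \eqref{eq:fekete}. Thus every discretization of an aperiodic pair has the limit $\T(X,\mu)$. We return to \eqref{eq:ergodic} after $(iii)$.

$(iii)$ Let $X_j\to X$ in $C^1$ and $\mu_j\to\mu$ weakly, with all supports inside one open ball. For each $j$ choose a discretization of $(X_j,\mu_j)$ nearly attaining the supremum. By applying a diffeomorphism equal to the identity on that ball, we can place all of these discretizations in one slightly larger ball. From the $j$-th one choose a term $(L_j,\eps_j)$ so far out that $\eps_j$, $|\eps_j\Ord(L_j)-\T(X_j,\mu_j)|$ and all the errors in Definition \ref{def:disc} are less than $1/j$. An $\eta$-orbit of $X_j$ is an $(\eta+\|X_j-X\|_{C^1})$-orbit of $X$, so these terms form a discretization of $(X,\mu)$. Therefore
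\begin{equation}\label{eq:continuity}
 \limsup_j\T(X_j,\mu_j)\le\T(X,\mu),\qquad \T(X_j,\mu_j)\to\T(X,\mu)\ \text{ if $(X,\mu)$ is aperiodic}.
\end{equation}
This gives $(iii)$, since $C^1$-convergent fields on $\Omega$ have $C^1$-convergent extensions.

Finally let $B$ be aperiodic. For almost every $x$ the time averages along its orbit converge to an ergodic measure $\mu_x$, and $(B,\mu_x)$ is aperiodic. For almost every $k$-tuple, the closed up orbits with weight $1/T$ discretize $(B,\sum_i\mu_{x_i})$ along any sequence $T\to\infty$. So the inner limit in \eqref{eq:ergodic} exists and equals $\T(B,\frac1k\sum_i\mu_{x_i})$. By the law of large numbers, $\frac1k\sum_i\mu_{x_i}$ converges almost surely to the normalized volume, and \eqref{eq:continuity} yields \eqref{eq:ergodic}. In the ergodic case $\mu_x$ is itself the normalized volume.
\end{proof}

\subsection{Lower bound for the $L^2$-energy}

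\begin{proof}[Proof of Theorem \ref{th:energy}]
Take a discretization of $B$, a cube $Q_0$ containing all $L_n$ in its interior, and $s>0$. For a rectangular box $Q$ let $l(Q)$ be the length of its longest side. If $l(Q)>s$, cut $Q$ perpendicularly to that side, within the middle third. By averaging, the cut can be chosen transverse to $L_n$ and meeting it in at most $3\operatorname{length}(L_n\cap Q)/l(Q)$ points. Starting from $Q_0$, repeat this until all boxes have $l\le s$. By \eqref{eq:tc} and Lemma \ref{lem:tangle}$(b)$, there is a chain of successive boxes $Q_0\supset\dots\supset Q_m$, with $l(Q_m)\le s<l(Q_{m-1})$, such that
\[
 \Ord(L_n)\le\frac{\tc(L_n\cap Q_m)}{\pi}+3\sum_{k<m}\frac{\operatorname{length}(L_n\cap Q_k)}{l(Q_k)} .
\]
Fix $x\in Q_m$. Three consecutive cuts decrease $l$ by a factor of at least $3/2$. If $y\in Q_k$ and $k<m$, then $\sqrt3\,l(Q_k)\ge\max\{s,|x-y|\}$. Summing a geometric series,
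\[
 \sum_{k<m,\ y\in Q_k}\frac1{l(Q_k)}\le\frac{9\sqrt3}{\max\{s,|x-y|\}} .
\]
As $27\sqrt3<47$, the second term in the bound for $\Ord(L_n)$ is at most $47\int_{L_n}\max\{s,|x-y|\}^{-1}$, integrated in $y$ with respect to arc length. These kernels are equicontinuous in $x$, so \eqref{eq:varifold} holds for them uniformly in $x$. Apply \eqref{eq:curv} to a fixed finite family of cubes of side $3s$, one of which contains $Q_m$. We obtain
\[
 \limsup_n\eps_n\Ord(L_n)\le Cs^3\|\nabla B\|_\infty+47\sup_x\int_\Omega\frac{|B(y)|}{|x-y|}\,dy .
\]
Letting $s\to0$ proves \eqref{eq:potential}. Among sets of given volume, $\int_\Omega|x-y|^{-2}dy$ is largest for the ball centered at $x$, where it equals $(48\pi^2\vol(\Omega))^{1/3}$. The Cauchy--Schwarz inequality gives $\T(B)^2\le47^2(48\pi^2\vol(\Omega))^{1/3}E_2(B)$. Applying this to $g_*B$ and using Theorem \ref{th:main}$(i)$, we get \eqref{eq:energy}.
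\end{proof}

\subsection{Flux tubes}
For coprime $N>0$ and $q$, let $\LL_{N,q}$ be the link obtained by replacing every component of $\LL$ with its $(N,q)$-cable, taken in the given framing.

\begin{lemma}\label{lem:tubes}
If $\theta$ is irrational and $q_n/N_n\to\theta$, then $\T(B_{\LL,\theta})=\Phi\,\lim_n\Ord(\LL_{N_n,q_n})/N_n$.
\end{lemma}

\begin{proof}
Extend $X_\theta$ to $\R^3$. Both $(B_{\LL,\theta},\vol|_\Omega)$ and $(X_\theta,f\vol)$ are aperiodic. Discretize the first pair by true orbit segments lying on distinct tori $r=\mathrm{const}$. After a change of time the same links discretize the second pair, so the two values of $\T$ agree.

Radial diffeomorphisms $r\mapsto h(r)$ of the tubes, equal to the identity near the cores and near the boundaries, preserve $X_\theta$. A suitable sequence of them pushes $f\vol$ to measures converging to the invariant measure $\mu_0$ which has mass $\Phi$ on the torus $r=r_0$ of each tube. By \eqref{eq:invariance} and \eqref{eq:continuity}, $\T(X_\theta,f\vol)=\T(X_\theta,\mu_0)$. The linear $(N_n,q_n)$-curves on these tori, with weight $\Phi/N_n$, discretize the aperiodic pair $(X_\theta,\mu_0)$.
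\end{proof}

For instance, by (O3) an unknotted tube with irrational twist has $\T=\Phi\min\{1,|\theta|\}$, while $\Hel=\theta\Phi^2$. The following estimate is proved in the appendix.

\begin{theorem}\label{th:cable}
Let $\LL$ be a fibered link with $\ell$ components, other than the unknot. There is a sign $\sigma=\pm1$ such that $\Ord(\LL_{N,\sigma q})\ge N-\ell$ for all coprime $N\ge2$ and $q\ge1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:positive}]
By Lemma \ref{lem:tubes} and Theorem \ref{th:cable}, or (O4) in the case of a knot, there is a sign $\sigma$ such that
\[
 \T(B_{\LL,\theta})\ge\Phi\qquad\text{for all irrational $\theta$ of sign $\sigma$}.
\]
Letting $\theta\to0$ and using upper semicontinuity proves $(i)$.

For $(ii)$, choose a ball in $\Omega$ disjoint from the tubes. Inside it choose an aperiodic field $B^*$ with $\Hel(B^*)=-\sigma\Phi^2$, namely a multiple of an unknotted tube with irrational twist of sign $-\sigma$. For $\theta$ as above put
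\[
 B'_\theta=B_{\LL,\theta}+\sqrt{\ell|\theta|}\,B^* .
\]
This field is aperiodic, has zero helicity, and tends to $B_\LL$ as $\theta\to0$. Discretize the two summands with the same weights, keeping the closing arcs in the tubes and in the ball respectively. The union is split and discretizes $B'_\theta$, so $\T(B'_\theta)\ge\Phi$ by (O1). By Theorem \ref{th:main}$(iii)$, $B'_\theta$ lies in the $C^1$-interior $\mathcal U$ of $\{\T>\Phi/2\}$. The energy bound is \eqref{eq:energy}.

For $(iii)$ we use Katok's smooth area preserving Bernoulli diffeomorphism $G$ of the disc $D$, which is the identity on $\partial D$ \cite{Katok}. It is obtained from the toral automorphism with matrix $\left(\begin{smallmatrix}5&8\\8&13\end{smallmatrix}\right)$. One slows the automorphism down by a radial factor near the four half-integer points, restores the area by a radial map, divides by $\pm1$, and blows up the point $(\frac12,\frac12)$. The matrix is symmetric, so the quarter turn of the torus conjugates it to its inverse, and all of these steps are compatible with the quarter turn. Hence $G$ is conjugate to $G^{-1}$ by an area and orientation preserving homeomorphism of $D$.

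Join $G$ to the identity by an area preserving isotopy fixing $\partial D$. Let $B$ be its suspension, placed with zero framing in a tube $D\times\R/\Z$ around a knot $K$. This field is ergodic, and its flux $\Phi$ is the area of $D$. Its helicity is the integral over $D\times D$ of the asymptotic winding number of pairs of points under $G$. That integral is unchanged by such conjugacies and changes sign when $G$ is inverted \cite{GG97}. So $\Hel(B)=0$.

A typical orbit segment making $p$ turns closes up to a closed $p$-braid in the tube, and its duration is $p$. By Lemma \ref{lem:tangle}$(d)$ and Theorem \ref{th:main}$(ii)$, $\T(B)\ge\Phi(\Ord(K)-3)$. For $K=T_{m,m+1}$ this equals $\Phi(m-4)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:discont}]
We use the mechanism of Wilson's plug \cite{Wilson}. Take an unknotted tube $D\times\R/\Z$ with framing $1$. A diameter of $D$ sweeps out a Hopf band. We may therefore take $B_\LL=b\,\partial_z$, where $b$ is a function on $D$ supported in two small discs and odd under the half turn of $D$. Then $b$ has mean zero on every circle $r=\mathrm{const}$, so $b=-\partial_\vartheta h$ for a smooth $h$ supported in an annulus. Let $W=w(r)\partial_\vartheta$, with $w$ compactly supported and equal to $1$ on this annulus. The volume preserving shear $z\mapsto z+h/\delta$ takes $B^\delta=B_\LL+\delta W$ to $\delta W$, whose energy is $\delta^2E_2(W)$.
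\end{proof}

\section{Comparison of links with the same flux}\label{sec:4}

Lemma \ref{lem:tangle}$(c)$ lets us change a link inside a flow box at a price proportional to the number of strands, however long the box is and however the strands are braided. We will cover an aperiodic flow by flow boxes of small total flux and exchange one discretization for the other box by box.

\subsection{Exchanging tangles one ball at a time}
Let $Q_1,\dots,Q_M$ be PL balls in $\R^3$, no two of whose boundaries share a $2$-dimensional piece. Triangulate $A=\bigcup Q_i$ so that each $Q_i$ is a subcomplex, and let $t_i$ be a height on $Q_i$ which is affine on simplices. Put $W=\bigcup\partial Q_i$. For links in general position define
\[
 c(L)=\sum_i\bigl(|L\cap\partial Q_i|+e_i(L)\bigr),\qquad d(L,L')=\sum_{\Delta\subset W}|L\cdot\Delta-L'\cdot\Delta| .
\]
Here $e_i(L)$ is the number of interior local extrema of $t_i$ on $L\cap Q_i$, the second sum runs over triangles, and the dot is the algebraic intersection number.

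\begin{proposition}\label{prop:compare}
There is a constant $\Lambda$, depending only on the triangulated family of balls, such that any two links $L,L'$ lying in a common ball in the interior of $A$ satisfy
\[
 |\Ord(L)-\Ord(L')|\le4\bigl(c(L)+c(L')\bigr)+\Lambda\,d(L,L').
\]
\end{proposition}

\begin{proof}
We first reduce to $d=0$. The cochain $\Delta\mapsto L\cdot\Delta-L'\cdot\Delta$ on $W$ is the coboundary of an integral $1$-cochain $a$ vanishing on $\partial A$: intersect the edges with a $2$-chain bounded by $L-L'$. The coboundary map on such $1$-cochains has a linear section over its image, which is a free abelian group. So we may choose $a$ with $\sum_e|a(e)|\le\Lambda_0\,d(L,L')$. For each edge $e$, add to $L'$ exactly $|a(e)|$ tiny, suitably oriented circles around $e$. They are split unknots, so $\Ord(L')$ does not change. Each increases $c(L')$ by a bounded amount, and afterwards $d=0$.

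For a tetrahedron $P$ let $i(P)$ be the least $i$ with $P\subset Q_i$. Call a triangle $\Delta$ an \emph{interface} if it separates tetrahedra $P,P'$ with $i(P)<i(P')$. Then $\Delta$ lies in $\partial Q_{i(P)}$, and hence in no other $\partial Q_j$. Since $L\cdot\Delta=L'\cdot\Delta$, we can do the following inside $P$. Cut the strands of $L'$ just before they reach $\Delta$, and pair up the loose ends and the points of $L\cap\Delta$ consistently with the orientations. Join each pair by a generic path with two edges in $P$. We call these paths the \emph{connectors} of $\Delta$. There are $\frac12(|L\cap\Delta|+|L'\cap\Delta|)$ of them.

For $0\le i\le M$, let $H_i$ be the link which equals $L$ in the tetrahedra with $i(P)>i$ and $L'$ in the others, with the connectors inserted at the interfaces for which $i(P)\le i<i(P')$. Then $H_0=L$ and $H_M=L'$. In passing from $H_{i-1}$ to $H_i$ we change the tetrahedra with $i(P)=i$, and we delete the connectors of the interfaces with $i(P')=i$. Such an interface lies in $Q_i$ but not in $\partial Q_i$, so its connectors lie in $Q_i$. A triangle of $\partial Q_i$ lying in an earlier ball is met by both links in the points of $L'$. Any other triangle of $\partial Q_i$ is met by both in the points of $L$. Thus $H_{i-1}$ and $H_i$ agree outside the interior of $Q_i$.

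The connectors of $\Delta$ can occur in $H_{i-1}\cap Q_i$ or $H_i\cap Q_i$ only for $i=i(P)$ and $i=i(P')$. Indeed, for an intermediate $i$ with $P\subset Q_i$ we would have $\Delta\subset\partial Q_i$. Each connector contributes at most three local extrema. Apply Lemma \ref{lem:tangle}$(c)$ and $(a)$ in $Q_i$ and sum over $i$. The boundary points and the extrema of $L$ and $L'$ contribute at most $c(L)+c(L')$, and the connectors at most $3(c(L)+c(L'))$.
\end{proof}

\subsection{Covers of small flux}
Fix a smooth probability density $\chi$ supported in the unit ball, and let $\chi_\rho(u)=\rho^{-3}\chi(u/\rho)$. For a compact piecewise smooth surface $\Sigma$ with unit normal $\mathbf n$ put
\[
 \mathcal F_\rho(\Sigma)=\int_\Sigma\int\chi_\rho(y-x)\,|X(x)\cdot\mathbf n(y)|\,d\mu(x)\,dA(y).
\]
By the area formula and \eqref{eq:varifold}, every discretization satisfies
\begin{equation}\label{eq:crofton}
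 \eps_n\int\chi_\rho(u)\,|(L_n+u)\cap\Sigma|\,du\longrightarrow\mathcal F_\rho(\Sigma).
\end{equation}
We write $N_\rho$ for a closed $\rho$-neighborhood.

\begin{proposition}\label{prop:cover}
Let $(X,\mu)$ be aperiodic, let $R$ be a closed ball, and let $\delta>0$. There are $\rho\in(0,1)$ and finitely many PL balls $Q_i$, whose interiors cover $R$ and no two of whose boundaries share a $2$-dimensional piece, such that $\sum_i\mathcal F_\rho(\partial Q_i)<\delta$. They are of two types:
\begin{itemize}
\item[$(a)$] cubes, for which $\sum_i\int_{N_\rho(Q_i)}|\nabla X|\,d\mu<\delta$;
\item[$(b)$] balls with a PL height $t_i$ such that $(dt_i)_y(X(x))\ge\frac12$ whenever $y\in Q_i$ and $|x-y|\le\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the zeros.} Let $Z=\{X=0\}$, and take a cubical grid of mesh $r$. For a grid cube meeting $Z\cap\supp\mu$, let $Q^\lambda$ be the concentric cube of side $\lambda r$. Since $|X|\le Cr$ on $Q^3$, the monotone function $m(\lambda)=\int_{Q^\lambda}|X|\,d\mu$ satisfies $m(3)\le Cr\,\mu(Q^3\setminus Z)$. Choose $\lambda\in(2,3)$ at which $m$ is differentiable and $m'(\lambda)\le m(3)$. Then
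\[
 \limsup_{\rho\to0}\mathcal F_\rho(\partial Q^\lambda)\le\limsup_{\rho\to0}\frac C\rho\int_{N_\rho(\partial Q^\lambda)}|X|\,d\mu\le\frac{C\,m'(\lambda)}r\le C\mu(Q^3\setminus Z),
\]
with constants independent of $r$. The cubes $Q^3$ have bounded overlap and lie in $N_{6r}(Z)$. As $r\to0$, both $\mu(N_{6r}(Z)\setminus Z)$ and $\int_{N_{6r}(Z)}|\nabla X|\,d\mu$ tend to zero, the latter by aperiodicity. We fix $r$ so that the cubes $Q^\lambda$ contribute less than $\delta/3$ to both sums, for all small $\rho$.

\emph{Step 2: long flow boxes.} Let $\Psi_t$ be the flow. The part $Y$ of $\supp\mu$ not covered by the interiors of these cubes is compact and contains no zeros. So $Y$ is covered by finitely many sets $\Psi_{(-a,a)}(D)$, where $D$ is an open transverse disc and the flow embeds $\bar D\times[-2a,2a]$. There $\mu=\nu\otimes dt$ for a finite transverse measure $\nu$. We claim that for every $\eta>0$ the set $\Psi_{(-a,a)}(D)$ is covered by the interiors of countably many embedded boxes $\Psi_{[\alpha,\beta]}(S)$, where the $S\subset D$ are closed squares with $\nu(\partial S)=0$ and $\sum\nu(S)<3\eta$.

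The first return map of $D$ is defined almost everywhere, invertible, $\nu$-preserving and aperiodic. Rokhlin's lemma provides a set $F\subset D$ of nonperiodic points, with $\nu(F)<\eta$, which meets almost every orbit through $D$. For $k\ge1$ let $F_k$ be the set of points of $F$ whose first return time to $F$ lies in $(k-1,k]$. By recurrence, the sets $\Psi_{[0,k]}(F_k)$ cover $D$ up to a null set, which we call $F_0$. Thus
\[
 \Psi_{(-a,a)}(D)\subset\bigcup_{k\ge0}\Psi_{(-a,k+a)}(F_k).
\]
For every $y\in F_k$ and every sufficiently small square $S\ni y$, the flow embeds $S\times[-a,k+a]$. For $k\ge1$ this holds because $y$ is not periodic, and for $k=0$ by the choice of $a$. Take an open set $O_k\supset F_k$ with $\nu(O_k)<\nu(F_k)+\eta2^{-k}$, and a dyadic grid whose lines are $\nu$-null. The maximal dyadic squares in $O_k$ with this embedding property cover $F_k$, and their total measure is at most $\nu(O_k)$. Enlarging them slightly proves the claim.

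By compactness, the interiors of finitely many boxes $Q=\Psi_{[\alpha,\beta]}(S)$ cover $Y$, with $\sum\nu(S)<\delta/6$. For each of them
\[
 \limsup_{\rho\to0}\mathcal F_\rho(\partial Q)\le2\nu(S).
\]
Indeed, the side $\Sigma$ of $Q$ is tangent to $X$, so $|X(x)\cdot\mathbf n(y)|\le C\rho$ in the integrand. Hence $\mathcal F_\rho(\Sigma)\le C\mu(N_\rho(\Sigma))$, which tends to $C\mu(\Sigma)=0$. The contribution of an end of $Q$ is an average, over its small translates, of the $\nu$-measure of their projections along the flow. It tends to $\nu(S)$.

\emph{Step 3.} The part of $R$ not yet covered is compact and disjoint from $\supp\mu$. Cover it by cubes disjoint from $\supp\mu$. Now fix $\rho$ so small that both sums are less than $\delta$, and that the time coordinate $t$ of each flow box satisfies $dt_y(X(x))\ge\frac34$ for $|x-y|\le\rho$. Finally, replace the charts of the flow boxes by $C^1$-close PL embeddings, and translate all the balls by tiny generic vectors. For fixed $\rho$, the covering property and the required inequalities persist.
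\end{proof}

\subsection{Proof of Key Lemma}
Let $R$ be a ball containing the $2$-neighborhoods of all $L_n$ and $L'_n$. Fix $\delta>0$ and take the cover of Proposition \ref{prop:cover}. Triangulate it so that the heights of type $(b)$ are affine on simplices. On the cubes we will use linear heights, whose choice does not affect the constant $\Lambda$ of Proposition \ref{prop:compare}.

The heights of type $(b)$ have finitely many differentials. Averaged over all rotations of the links, the number of local extrema of these linear functions on the closing arcs is $o(1/\eps_n)$, by Milnor's formula. The same holds for the average over rotations by angles at most $\alpha_n$, if $\alpha_n\to0$ slowly enough. Such rotations take discretizations to discretizations. We may therefore assume that this number is $o(1/\eps_n)$ for $L_n$ and $L'_n$ themselves.

Translate both links by the same random vector $u$ with density $\chi_\rho$. They are almost surely in general position. We estimate the mean of the terms in Proposition \ref{prop:compare}.
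\begin{itemize}
\item By \eqref{eq:crofton}, the intersections of the two links with the spheres $\partial Q_i$ contribute at most $(2\delta+o(1))/\eps_n$.
\item On each cube choose a linear height whose number of extrema on the two links together is at most their total curvature in the cube. By \eqref{eq:curv}, the cubes contribute at most $(2\delta+o(1))/\eps_n$ extrema.
\item In a ball of type $(b)$ the height increases along the flow arcs when $n$ is large. Extrema occur only at ends of arcs, on closing arcs inside tetrahedra, or where closing arcs cross triangles. The mean number of each kind is $o(1/\eps_n)$.
\end{itemize}

It remains to estimate $d$. Let $\mathbf A_n$ be the Biot--Savart field of the current $\eps_n(L_n-L'_n)$. These currents have bounded mass and, by \eqref{eq:varifold}, tend weakly to zero. The Biot--Savart kernel is locally the sum of a continuous kernel and one of arbitrarily small $L^1$ norm, so $\mathbf A_n\to0$ in $L^1_{\mathrm{loc}}$. By the Gauss formula for the linking number,
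\[
 \eps_n\bigl((L_n+u)\cdot\Delta-(L'_n+u)\cdot\Delta\bigr)=\oint_{\partial\Delta-u}\mathbf A_n\cdot d\mathbf x .
\]
Integrating the absolute value against $\chi_\rho(u)\,du$ shows that the mean of $d(L_n+u,L'_n+u)$ is $o(1/\eps_n)$.

Translations do not change $\Ord$, so Proposition \ref{prop:compare} gives
\[
 \limsup_n\ \eps_n|\Ord(L_n)-\Ord(L'_n)|\le16\,\delta .
\]
Since $\delta$ was arbitrary, the Key Lemma follows.\hfill$\Box$

\section*{Appendix: Proof of Theorem \ref{th:cable}}

A knot $K$ with a Seifert surface $S$ in a closed oriented $3$-manifold $Y$ gives a filtration $\dots\subset\mathscr F_s\subset\mathscr F_{s+1}\subset\dots$ of $\widehat{CF}(Y)$, whose successive quotients have homology $\widehat{HFK}(Y,K,s)$. It depends only on the relative homology class of $S$. For $Y=S^3$ we have $HFL^-(K)=\bigoplus_sH_*(\mathscr F_s)$, with $v$ induced by the inclusions. We use the following results.
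\begin{itemize}
\item[(A1)] $\widehat{HFK}(Y,K,s)=0$ if $|s|$ exceeds the genus of $S$ \cite[Theorem 5.1]{OS04}.
\item[(A2)] Let $\gamma$ be a framed knot disjoint from $S$. The handle cobordism between $Y$ and the surgered manifold $Y_{\pm1}(\gamma)$ induces a filtered chain map. In each grading $s$, the induced map on $\widehat{HFK}$ fits into an exact triangle with third term $\widehat{HFK}(Y_0(\gamma),K,s)$ \cite[\S8]{OS04}.
\item[(A3)] Let $K$ be fibered of genus $g>0$, supporting a contact structure $\xi$. For $(-Y,K)$ the group $H_*(\mathscr F_{-g})$ is $\F$. The image of its generator in $\widehat{HF}(-Y)$ is zero if $\xi$ is overtwisted, and nonzero if $\xi$ is Stein fillable \cite{OS05}.
\item[(A4)] If $N,q>0$ are coprime, the $(N,q)$-cable of all binding components of an open book is the binding of an open book supporting a contactomorphic contact structure \cite[Theorem 1.8]{BEV}. Plumbing a positive Hopf band also preserves the supported structure.
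\item[(A5)] An open book supporting a tight structure has right-veering monodromy \cite{HKM}.
\end{itemize}

\begin{proof}
Let $(F,\phi)$ be the open book of $\LL$. If both $\LL$ and its mirror image supported tight structures, then $\phi$ and $\phi^{-1}$ would be right-veering. Then $\phi$ would be isotopic to the identity, and $F$ would be a disc because the ambient manifold is $S^3$. So one of the two supports an overtwisted structure. We assume that $\LL$ does, and prove the theorem with $\sigma=1$. In the other case we reflect the whole construction, take $\sigma=-1$, and use (O3) for the knot $K_\phi$ below.

For any monodromy $\psi$ of $F$ let $Y_\psi$ be the manifold with open book $(F,\psi)$. Take the $(N,q)$-cable of its binding. Outside a neighborhood $V$ of the binding, the fiber of the cable consists of $N$ pages $F\times\{a_j\}$, with $0<a_1<\dots<a_N<1$, in the mapping torus of $\psi$. Every component of the part of the fiber inside $V$ meets the cable. Choose $\ell-1$ disjoint arcs in the fiber, lying in $V$ and in the lowest page $F\times\{a_1\}$, which connect the $\ell$ boundary components. Plumb positive Hopf bands along them, within a small neighborhood of these arcs.

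We obtain a fibered knot $K_\psi\subset Y_\psi$ whose fiber $S$ has a genus $g$ independent of $\psi$. By (A4) it supports the contact structure of $(F,\psi)$. The knot $K_\phi\subset S^3$ is obtained from $\LL_{N,q}$ by $\ell-1$ oriented band moves. By (O2) it suffices to prove
\[
 \Ord(K_\phi)\ge N-1 .
\]

Call a simple closed curve $\gamma\subset F$ \emph{admissible} if every component of $F\setminus\gamma$ meets $\partial F$. Dehn twists along admissible curves generate the mapping class group of $F$ relative to the boundary \cite[Chapter 4]{FM}. Place an admissible $\gamma$ on a page above $F\times\{a_N\}$, with the page framing. It is disjoint from $S$. Surgery on $\gamma$ with coefficient $\pm1$ turns $(Y_\psi,K_\psi)$ into $(Y_{\psi'},K_{\psi'})$, where $\psi'$ differs from $\psi$ by a Dehn twist along $\gamma$.

After $0$-surgery, $\gamma$ bounds a disc. Extending this disc along the vertical annulus below $\gamma$, we can compress the pages $F\times\{a_N\},\dots,F\times\{a_2\}$ one after another. By admissibility every component of the resulting surface meets its boundary, which is a knot. So the surface is connected, it is homologous to $S$, and its genus is $g-(N-1)$. By (A1), the third term of the triangle (A2) vanishes for $s\le-g+N-2$. This holds for either orientation of the manifolds.

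By the five lemma, the filtered map of (A2) induces isomorphisms between the groups $H_*(\mathscr F_s)$ of $(-Y_\psi,K_\psi)$ and of $(-Y_{\psi'},K_{\psi'})$ for all $s\le-g+N-2$, compatible with the inclusions. It follows that the rank of
\[
 j_\psi:\ H_*(\mathscr F_{-g})\longrightarrow H_*(\mathscr F_{-g+N-2})
\]
does not depend on $\psi$. For $\psi=\mathrm{id}$ the contact structure is Stein fillable, so $j_{\mathrm{id}}\ne0$ by (A3). Hence $j_\phi\ne0$.

In other words, the generator $x$ of $H_*(\mathscr F_{-g})$ for the mirror image of $K_\phi$ satisfies $v^{N-2}x\ne0$. But $K_\phi$ supports an overtwisted structure, so by (A3) the class $x$ maps to zero in $\widehat{HF}(-S^3)$, which means that it is a torsion element. With (O3) this gives $\Ord(K_\phi)\ge N-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Akh} P.~M. Akhmet'ev. On a higher integral invariant for closed magnetic lines. \emph{J. Geom. Phys.}, 74:381--391, 2013.

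\bibitem{AE} A.~Alishahi and E.~Eftekhary. Knot Floer homology and the unknotting number. \emph{Geom. Topol.}, 24:2435--2469, 2020.

\bibitem{Arnold86} V.~Arnold. The asymptotic Hopf invariant and its applications. \emph{Selecta Math. Soviet.}, 5:327--345, 1986.

\bibitem{AK} V.~Arnold and B.~Khesin. \emph{Topological methods in hydrodynamics}. Springer, 1998.

\bibitem{BM} S.~Baader and J.~March\'e. Asymptotic Vassiliev invariants for vector fields. \emph{Bull. Soc. Math. France}, 140:569--582, 2012.

\bibitem{BEV} K.~Baker, J.~Etnyre, and J.~Van Horn-Morris. Cabling, contact structures and mapping class monoids. \emph{J. Differential Geom.}, 90:1--80, 2012.

\bibitem{Berger} M.~Berger. Third-order link integrals. \emph{J. Phys. A}, 23:2787--2793, 1990.

\bibitem{Bessa} M.~Bessa. A generic incompressible flow is topological mixing. \emph{C. R. Math. Acad. Sci. Paris}, 346:1169--1174, 2008.

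\bibitem{DR} P.~Dehornoy and A.~Rechtman. The trunkenness of a volume-preserving vector field. \emph{Nonlinearity}, 30:4089--4110, 2017.

\bibitem{Eft} E.~Eftekhary. Rational tangle replacements and knot Floer homology. arXiv:2203.09319.

\bibitem{EPT} A.~Enciso, D.~Peralta-Salas, and F.~Torres de Lizaur. Helicity is the only integral invariant of volume-preserving transformations. \emph{Proc. Natl. Acad. Sci. USA}, 113:2035--2040, 2016.

\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{FH} M.~Freedman and Z.-X. He. Divergence-free fields: energy and asymptotic crossing number. \emph{Ann. of Math.}, 134:189--229, 1991.

\bibitem{GG97} J.-M. Gambaudo and \'E.~Ghys. Enlacements asymptotiques. \emph{Topology}, 36:1355--1379, 1997.

\bibitem{GG01} J.-M. Gambaudo and \'E.~Ghys. Signature asymptotique d'un champ de vecteurs en dimension 3. \emph{Duke Math. J.}, 106:41--79, 2001.

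\bibitem{HKP} J.~Hom, S.~Kang, and J.~Park. Ribbon knots, cabling, and handle decompositions. arXiv:2003.02832.

\bibitem{HLP} J.~Hom, T.~Lidman, and J.~Park. Unknotting number and cabling. arXiv:2206.04196.

\bibitem{HKM} K.~Honda, W.~Kazez, and G.~Mati\'c. Right-veering diffeomorphisms of compact surfaces with boundary. \emph{Invent. Math.}, 169:427--449, 2007.

\bibitem{JMZ} A.~Juh\'asz, M.~Miller, and I.~Zemke. Knot cobordisms, bridge index, and torsion in Floer homology. \emph{J. Topol.}, 13:1701--1724, 2020.

\bibitem{Katok} A.~Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.}, 110:529--547, 1979.

\bibitem{KMS} B.~Khesin, G.~Misio{\l}ek, and A.~Shnirelman. Geometric hydrodynamics in open problems. arXiv:2205.01143.

\bibitem{Kom1} R.~Komendarczyk. The third order helicity of magnetic fields via link maps. \emph{Comm. Math. Phys.}, 292:431--456, 2009.

\bibitem{Kom2} R.~Komendarczyk. The third order helicity of magnetic fields via link maps II. arXiv:0906.3494.

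\bibitem{Kud} E.~Kudryavtseva. Helicity is the only invariant of incompressible flows whose derivative is continuous in the $C^1$ topology. \emph{Math. Notes}, 99:611--615, 2016.

\bibitem{LS} P.~Laurence and E.~Stredulinsky. Asymptotic Massey products, induced currents and Borromean torus links. \emph{J. Math. Phys.}, 41:3170--3191, 2000.

\bibitem{Melikhov} S.~A. Melikhov. Satellites and invariants of links. arXiv:2609.33309.

\bibitem{Milnor} J.~Milnor. On the total curvature of knots. \emph{Ann. of Math.}, 52:248--257, 1950.

\bibitem{Moffatt85} H.~K. Moffatt. Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. I. \emph{J. Fluid Mech.}, 159:359--378, 1985.

\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o. \emph{Grid homology for knots and links}. American Mathematical Society, 2015.

\bibitem{OS04} P.~Ozsv\'ath and Z.~Szab\'o. Holomorphic disks and knot invariants. \emph{Adv. Math.}, 186:58--116, 2004.

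\bibitem{OS05} P.~Ozsv\'ath and Z.~Szab\'o. Heegaard Floer homology and contact structures. \emph{Duke Math. J.}, 129:39--61, 2005.

\bibitem{OS08} P.~Ozsv\'ath and Z.~Szab\'o. Holomorphic disks, link invariants and the multi-variable Alexander polynomial. \emph{Algebr. Geom. Topol.}, 8:615--692, 2008.

\bibitem{Pardon} J.~Pardon. On the distortion of knots on embedded surfaces. \emph{Ann. of Math.}, 174:637--646, 2011.

\bibitem{Robinson} R.~C. Robinson. Generic properties of conservative systems. \emph{Amer. J. Math.}, 92:562--603, 1970.

\bibitem{Wilson} F.~W. Wilson. On the minimal sets of non-singular vector fields. \emph{Ann. of Math.}, 84:529--536, 1966.

\end{thebibliography}
\end{document}
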